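# Liouville theorems for super-Brownian motion: the critical dimensions 6 and 16

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonnegative harmonic function of super-Brownian motion on $\mathbb R^d$ is affine in the total mass if and only if $d\le5$. The same holds for critical binary branching Brownian motion. For Dynkin's $X$-harmonic functions on $\mathbb R^d$, the statement holds if and only if $d\le15$. In these dimensions the minimal Martin boundary therefore has exactly two points. The proofs rest on a Harnack inequality for the coefficients of power series solutions of $\partial_tw-\Delta w=w^2$, with a constant independent of the degree.

## 1. Introduction

Let $(X_t,P_\mu)$ be super-Brownian motion (SBM) on $\mathbb R^d$, and let $X_D$ be its exit measure from a bounded open set $D$. We normalise the log-Laplace equations as $\partial_tV=\Delta V-V^2$ and $\Delta V=V^2$. Other normalisations differ by a rescaling of mass and time. Write $|\mu|$ for the total mass of $\mu$.

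There are two standard notions of harmonicity for a Borel function $H$ of a finite measure, with values in $[0,\infty)$.

* $H$ is **harmonic** if $E_\mu H(X_t)=H(\mu)$ for all $\mu$ and all $t>0$.
* $H$, defined on measures with compact support in a domain $E$, is **$X$-harmonic** in $E$ if $E_\mu H(X_D)=H(\mu)$ whenever $\operatorname{supp}\mu\subset D\Subset E$.

The first definition also applies to critical binary branching Brownian motion (BBM). Here $\mu$ is a finite point measure, and each particle moves with generator $\Delta$, splits in two at rate 1 and dies at rate 1.

The Martin boundary problem asks for all such functions, or for the extreme rays of the cone they form. Two examples are $1$ and $|\mu|$. The second corresponds to conditioning on non-extinction [EP1].

### Previous results

Overbeck [O1] studied transforms of SBM by special classes of space-time harmonic functions, and computed Martin boundaries of non-spatial branching processes [O2]. Dynkin [D1] constructed exit laws and excessive functions of superprocesses from those of the spatial motion.

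Dynkin posed the problem for $X$-harmonic functions in [D2]. He developed the abstract exit boundary in [D3], and represented extreme functions as almost sure limits of Radon–Nikodym densities in [D5]. Particular families in bounded domains were constructed in [SV, SS2], and extremality results were proved by Verzani [V] and Sezer [Se]. Sezer leaves the completeness of the known families open. To my knowledge, no complete classification was known for either notion in any dimension $d\ge2$.

For comparing initial states, the known results were mutual absolute continuity of the laws ([EP2], [D4, Theorem 5.3.2]) and a theorem of Salisbury and Sezer [SS1]. The latter compares the $n$-th moment densities of $X_D$ from two starting points up to a factor $\lambda^n$.

### New results

**Theorem 1.** For SBM and for critical binary BBM on $\mathbb R^d$ with $d\le5$, every nonnegative harmonic function is $a+b|\mu|$ with $a,b\ge0$. For every $d\ge6$ there are others.

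**Theorem 2.** If $d\le15$, every nonnegative $X$-harmonic function in $\mathbb R^d$ is $a+b|\mu|$ with $a,b\ge0$. For every $d\ge16$ there are others.

No growth or continuity assumption is made. Theorem 2 solves Dynkin's problem for the whole space when $d\le15$. We do not describe the larger boundaries that appear above the two thresholds.

The proof also upgrades absolute continuity to a Harnack inequality.

**Theorem 3.** Consider SBM, and let $\mu,\mu'$ be nonzero with compact support.

(a) If $d\le5$ and $0<s<t$, then $P_\mu(X_s\in\cdot)\le C\,P_{\mu'}(X_t\in\cdot)$ for some finite $C$.

(b) If $d\le15$ and both supports lie in a bounded smooth domain $D$, then $P_\mu(X_D\in\cdot)\le C\,P_{\mu'}(X_D\in\cdot)$ for some finite $C$.

Each statement fails in every higher dimension.

Part (b) compares moments of all orders with a single constant. As a by-product, the finiteness conjecture in [SS1, §2] is true for $d\le15$ and false for $d\ge16$; see Section 7.

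### Method

The key idea of [SS1] is to split each step of the quadratic moment recursion into two parts. The near field carries a small factor, and the far field obeys a linear Harnack inequality. This is iterated over nested domains with summable gaps. That paper uses the idea to prove finiteness of exit densities in bounded domains, and does not address classification.

We apply it to bounds of the form $MT^k$ for products of $k$ factors. The splitting replaces $M$ by a smaller power of $M$, at the price of increasing $T$ (Section 3). A compactness argument then restores $T$ to a universal value, at the price of a constant factor in $M$ (Section 5). The dimension restrictions enter only in this second step. Together the two steps give $M\le C\sqrt M$.

## 2. A coefficientwise Harnack inequality

Let $\mathcal A$ be $\mathbb R[\xi_1,\dots,\xi_m]$ modulo the monomials of degree greater than $N$. The order $\preceq$, absolute values, suprema, infima and integrals in $\mathcal A$ are all taken coefficientwise. Multiplication by an element $\succeq0$ preserves the order, and $|ab|\preceq|a||b|$. Elements without constant term are nilpotent.

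For $z=(x,t)$ put $|z|=\max(|x|,|t|^{1/2})$. Let $Q_r(z)$ be the open ball for this distance, and write $Q_r=Q_r(0)=B_r\times(-r^2,r^2)$. Put $L=\partial_t-\Delta$.

A **solution** is a smooth $\mathcal A$-valued function $w\succeq0$ on a neighbourhood of $\overline{Q_{10}}$, without constant term, such that
$$w^2-w\preceq Lw\preceq w^2. \tag{1}$$
These inequalities are preserved by the rescaling $r^2w(x_0+rx,t_0+r^2t)$ for $r\le1$. We work in one of two fixed cases:

* **(P)** $d\le5$;
* **(E)** $d\le15$, and all solutions considered are independent of $t$.

Define
$$U_\rho=\sup_{Q_\rho}w,\qquad A=\inf_{x\in B_5}w(x,36),\qquad W=\inf_{x\in B_1}w(x,64).$$
Constants $c,C$ depend only on $d$ unless otherwise indicated. In particular they do not depend on $m$, $N$ or $w$.

**Theorem 4.** In cases (P) and (E), every solution satisfies $U_1^k\preceq C^kW$ for all $k\ge1$.

We begin with estimates that hold in all dimensions.

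**Lemma 5.**

(a) If $Q_\delta(z)\subset Q_{10}$, then
$$w(z)\preceq\delta^2\Big(\sup_{Q_\delta(z)}w\Big)^2+C\operatorname{avg}_{Q_\delta(z)}w.$$

(b) For $|s|\le32$ we have $\int_{B_5}w(y,s)\,dy\preceq CA$.

(c) For $k\ge1$ we have $A^k\preceq C^kW$.

*Proof.* (a) Let $z=(x,t)$. Let $f$ be a coefficient of $w$, and $\Lambda$ the same coefficient of $(\sup_{Q_\delta(z)}w)^2$. On $Q_\delta(z)$, the function $g(x',t')=f(x',t')-\Lambda(t'-t+\delta^2)$ satisfies $Lg\le0$ and $g_+\le f$. Apply the mean value inequality $g(z)\le C\operatorname{avg}_{Q_\delta(z)}g_+$.

(b) Let $p$ be the Dirichlet heat kernel of $\Delta-1$ in $B_{10}$. By (1) and the maximum principle, for $s<t$,
$$w(x,t)\succeq\int p_{t-s}(x,y)w(y,s)\,dy+\int_s^t\!\!\int p_{t-\tau}(x,y)w(y,\tau)^2\,dy\,d\tau. \tag{2}$$
Take $t=36$, and use that $p_\tau(x,y)\ge c$ for $x,y\in B_5$ and $4\le\tau\le68$.

(c) We have $\int_{B_5}p_\tau(x,y)\,dy\ge c$ for $x\in B_5$ and $0<\tau\le28$. By (2), the function $a(\tau)=\inf_{B_5}w(\cdot,36+\tau)$ satisfies
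$$a(\tau)\succeq cA+c\int_0^\tau a(s)^2\,ds.$$
The series $\sum_{k\ge1}(cA)^k(c\tau)^{k-1}$ solves the corresponding equation. By induction on the degree, it is $\preceq a(\tau)$. Finally, $a(28)\preceq W$. ∎

## 3. Near and far fields

Put $\theta=1/(d+2)$.

**Lemma 6.** Let $1\le\rho<\rho'\le4$ and $T\ge1$. There is $T'=T'(d,T,\rho'-\rho)\ge1$ such that, for every $M\ge1$,
$$U_{\rho'}^k\preceq MT^kW\ \text{ for all }k\ge1
\quad\Longrightarrow\quad
U_\rho^k\preceq M^{1-\theta}(T')^kW\ \text{ for all }k\ge1.$$
Moreover, every solution satisfies $U_1^k\preceq C_NW$ for all $k\ge1$, where $C_N$ depends only on $d$ and $N$.

*Proof.* Let $0<\delta\le(\rho'-\rho)/2$. Put $\delta_g=2^{-g}\delta$, $\rho_0=\rho$ and $\rho_{g+1}=\rho_g+\delta_g$. Lemma 5(a) gives
$$U_{\rho_g}\preceq\delta_g^2U_{\rho_{g+1}}^2+Z_g,\qquad
Z_g=C\sup_{z\in Q_{\rho_g}}\operatorname{avg}_{Q_{\delta_g}(z)}w. \tag{3}$$
The far field $Z_g$ has two bounds, the second from Lemma 5(b):
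$$Z_g\preceq CU_{\rho'},\qquad Z_g\preceq C\delta_g^{-(d+2)}A. \tag{4}$$

Define polynomials in variables $y_0,\dots,y_{N-1}$ by
$$F_N=0,\qquad F_g=y_g+\delta_g^2F_{g+1}^2.$$
They have nonnegative coefficients and no constant term. The $U$'s also have no constant term, so downward induction in (3) gives $U_{\rho_g}\preceq F_g(Z)$ in degrees at most $N-g$. Hence
$$U_\rho^k\preceq F_0(Z)^k.$$

By the second bound in (4) and Lemma 5(c), each monomial satisfies
$$Z_{g_1}\cdots Z_{g_l}\preceq\Big(\prod_{i=1}^lC\delta_{g_i}^{-(d+2)}\Big)W. \tag{5}$$
Since $U_1^k=0$ for $k>N$, this proves the last assertion.

Under the hypothesis, the same monomial is also $\preceq M(CT)^lW$. The smaller of two numbers is at most any weighted geometric mean of them. Combining the two bounds therefore gives
$$Z_{g_1}\cdots Z_{g_l}\preceq M^{1-\theta}\Big(\prod_{i=1}^l\frac{\Gamma}{\delta_{g_i}}\Big)W,\qquad \Gamma=CT.$$
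Thus $U_\rho^k\preceq M^{1-\theta}F_0(y)^kW$, evaluated at the real numbers $y_g=\Gamma/\delta_g$.

Choose $\delta\le1/(16\Gamma)$. Then $F_g(y)\le2\Gamma/\delta_g$ by downward induction, because
$$\Gamma/\delta_g+\delta_g^2(4\Gamma/\delta_g)^2\le2\Gamma/\delta_g.$$
Take $T'=2\Gamma/\delta$. ∎

## 4. A bound for real-valued solutions

**Lemma 7.** Let $v\ge0$ be a continuous real function on $Q_3$ with $v^2-v\le Lv\le v^2$ in distributions. In case (E), assume also that $v$ is independent of $t$ and that
$$2\int v\psi^2\le\int(|\nabla\psi|^2+\psi^2)\qquad\text{for all }\psi\in C_c^1(B_{5/2}). \tag{6}$$
Then $v\le C$ on $Q_2$.

*Proof in case (P).* We use Quittner's theorem [Q, Theorem 1]: if $p>1$ and $p(d-2)<d+2$, then $Lv=v^p$ has no positive classical solution on $\mathbb R^d\times\mathbb R$. For $p=2$ the condition is $d\le5$. The reduction to this theorem follows [PQS].

Suppose the bound fails along a sequence $v_n$. Let $z_n$ maximise $(5/2-|z|)^2v_n(z)$ on $\overline{Q_{5/2}}$. Put $\varepsilon_n=5/2-|z_n|$ and $r_n=v_n(z_n)^{-1/2}$. Then $\varepsilon_n/r_n\to\infty$ and $r_n\to0$.

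Rescale $v_n$ by $r_n$ around $z_n$. On $Q_{\varepsilon_n/(2r_n)}$, the rescaled functions satisfy
$$\tilde v_n(0)=1,\qquad 0\le\tilde v_n\le4,\qquad |L\tilde v_n-\tilde v_n^2|\le4r_n^2.$$
By interior estimates, a subsequence converges to a bounded entire classical solution of $Lv=v^2$ with $v\ge0$ and $v(0)=1$. It is positive, by the strong maximum principle and forward uniqueness of bounded solutions. This contradicts Quittner's theorem.

*Proof in case (E).* We use the test function argument of Crandall and Rabinowitz [CR]. Since $\Delta v$ is locally bounded, $v$ is $C^1$. Put $\gamma=10/3$ and $p=2\gamma+1=23/3$. Let $\eta$ be a cutoff supported in $B_{5/2}$.

Use $\psi=v^\gamma\eta$ in (6). Bound the resulting term $\int v^{2\gamma-2}|\nabla v|^2\eta^2$ by testing $-\Delta v\le v^2$ against $v^{2\gamma-1}\eta^2$. After integrating the cross terms by parts, we get
$$\Big(2-\frac{\gamma^2}{2\gamma-1}\Big)\int v^p\eta^2\le C\int v^{p-1}\big(\eta^2+|\nabla\eta|^2+|\Delta(\eta^2)|\big).$$
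The constant on the left is $2/51>0$.

Take $\eta=\zeta^p$, where $0\le\zeta\le1$ is a smooth cutoff equal to 1 on $B_{9/4}$. Then $\int(v\zeta^2)^p\le C\int(v\zeta^2)^{p-1}$. Hölder's inequality gives $\|v\|_{L^p(B_{9/4})}\le C$.

Thus $-\Delta v\le v\cdot v$, with a potential bounded in $L^p$ and $p>15/2\ge d/2$. Local boundedness of subsolutions [HL, Theorem 4.1] gives $v\le C$ on $B_2$. ∎

## 5. Restoring the exponential rate

Let $\mathcal N$ be the linear operator that multiplies each monomial by its degree. It is a derivation of $\mathcal A$. For $a,b$ without constant term, $a\preceq b$ is equivalent to $\mathcal Na\preceq\mathcal Nb$. Put $\Phi=\mathcal NA$.

**Lemma 8.** There is $K=K(d)\ge1$, and for each $T\ge1$ a constant $C_T$, with the following property. Suppose $b\succeq0$ and $U_3b\preceq Tb$. In case (E), suppose also that $b=\Phi b'$ with $b'\succeq0$. Then
$$U_1^kb\preceq C_TK^kb\qquad\text{for all }k\ge0.$$

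*Proof.* Fix $K\ge1$ and $T$, and suppose that no constant $C_T$ works. We show that $K\le K_0$ for some $K_0=K_0(d)$. Any $K>\max(K_0,1)$ then has the stated property.

For each $j\ge1$ there are an algebra $\mathcal A_j$, a solution $w_j$, an admissible $b_j$, an integer $k_j$ and a coefficient functional $\ell_j$ such that
$$\ell_j(U_{1,j}^{k_j}b_j)>jK^{k_j}\ell_j(b_j).$$

**Step 1: a positive homomorphism.** Let $\mathcal B$ be the set of sequences $a=(a_j)$, with $a_j\in\mathcal A_j$, for which some $\lambda\ge0$ satisfies $|a_j|b_j\preceq\lambda b_j$ for all $j$. Let $\|a\|$ be the least such $\lambda$. Then $\mathcal B$ is a commutative unital algebra, closed under $a\mapsto|a|$, and $\|\cdot\|$ is a submultiplicative seminorm.

Let $\mathcal B_+$ be the set of nonnegative sequences in $\mathcal B$. It spans $\mathcal B$. We write $w(z)$ and $U_\rho$ for the corresponding sequences. For $z\in Q_3$ and $\rho\le3$, they lie in $\mathcal B_+$ and have seminorm at most $T$.

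Define
$$\omega_j(a)=\Sigma_j^{-1}\sum_{i\ge0}K^{-i}\ell_j(a_jU_{1,j}^ib_j),$$
where $\Sigma_j$ is chosen so that $\omega_j(1)=1$. The sum is finite by nilpotency, and $\Sigma_j>j\ell_j(b_j)$. Shifting the index $i$ gives
$$|\omega_j(U_1a)-K\omega_j(a)|=K|\ell_j(a_jb_j)|/\Sigma_j\le K\|a\|/j.$$

Let $\mathcal C$ be the convex cone of linear functionals $\omega$ on $\mathcal B$ such that, for all $a,a'\in\mathcal B_+$,
$$0\le\omega(aa')\le\|a\|\,\omega(a'),\qquad \omega(U_1a)=K\omega(a).$$
The first condition implies $|\omega(a)|\le\|a\|\omega(1)$ on $\mathcal B$. Hence the base $\{\omega\in\mathcal C:\omega(1)=1\}$ is compact for pointwise convergence. Each $\omega_j$ satisfies the first condition, so the sequence $(\omega_j)$ has a cluster point, and this point lies in the base.

The cone $\mathcal C$ is invariant under the maps $\omega\mapsto\omega(a\,\cdot)$ for $a\in\mathcal B_+$. We find a common eigenvector by a Krein–Rutman type argument. By compactness and Zorn's lemma, there is a minimal nonzero closed convex invariant subcone $\mathcal C'$.

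Fix $a\in\mathcal B_+$. The continuous map $\omega\mapsto\omega((1+a)\,\cdot)/\omega(1+a)$ preserves the base of $\mathcal C'$. By the Schauder–Tychonoff theorem it has a fixed point, which satisfies $\omega(a\,\cdot)=\lambda_a\omega$ for some $\lambda_a$. The elements of $\mathcal C'$ satisfying this equation form a nonzero closed convex invariant subcone. By minimality, it is all of $\mathcal C'$.

Consequently, any $\chi$ in the base of $\mathcal C'$ is an algebra homomorphism $\mathcal B\to\mathbb R$ with
$$\chi\ge0\text{ on }\mathcal B_+,\qquad|\chi(a)|\le\|a\|,\qquad\chi(U_1)=K.$$

**Step 2: a real solution.** Put $v(z)=\chi(w(z))$ for $z\in Q_3$. Apply the interior Hölder estimate for the heat operator to each coefficient. For $\rho<3$ it gives
$$|w(z)-w(z')|\preceq C_\rho|z-z'|^{1/2}(U_3+U_3^2),\qquad z,z'\in Q_\rho.$$
Thus $z\mapsto w(z)$ is continuous for $\|\cdot\|$, and $v$ is continuous.

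Let $\pi$ be a finite signed measure with compact support in $(Q_3)^n$. Riemann sums converge in $\|\cdot\|$, so
$$\chi\Big(\int w(z_1)\cdots w(z_n)\,d\pi\Big)=\int v(z_1)\cdots v(z_n)\,d\pi. \tag{7}$$
Integrate (1) against a nonnegative test function and apply $\chi$. This gives $v^2-v\le Lv\le v^2$ in distributions.

**Step 3: stability in case (E).** Here $v$ is independent of $t$. Let $B=B_{5/2}$, and let $G$ be the Dirichlet Green operator of $1-\Delta$ on $B$.

Work first in one $\mathcal A_j$, and put $\phi=\mathcal Nw$. Apply $\mathcal N$ to (1), to the definition of $A$ and to Lemma 5(b). This gives
$$(1-\Delta)\phi\succeq2w\phi,\qquad\phi\succeq\Phi\text{ on }B,\qquad\int_B\phi\preceq C\Phi.$$
Write $\mathcal K_wf=2G(wf)$. By the maximum principle, $\phi\succeq\mathcal K_w^n\phi\succeq\Phi\,\mathcal K_w^n1$ for every $n$. Integrate over $B$ and multiply by $b'$. We obtain
$$\Big\|\int_B\mathcal K_w^n1\Big\|\le C\qquad\text{for all }n.$$

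By (7), $\int_B\mathcal K_v^n1\le C$ for all $n$. So for $0<\tau<1$, the function $f=\sum_{n\ge0}\tau^n\mathcal K_v^n1$ is integrable. It satisfies $f\ge1$ and $(1-\Delta)f=1+2\tau vf$, and it is $C^1$ by elliptic regularity. Testing this equation against $\psi^2/f$ gives
$$2\tau\int v\psi^2\le\int\psi^2+\int\nabla f\cdot\nabla(\psi^2/f)\le\int(\psi^2+|\nabla\psi|^2).$$
Letting $\tau\uparrow1$ proves (6).

**Step 4: bounding $\chi(U_1)$.** In both cases, Lemma 7 now gives $v\le C$ on $Q_2$. One more argument is needed, because $\chi$ need not commute with suprema.

Let $r_n=2^{-n}r_0$ with $r_0\le1/10$. Put $\rho_0=1$ and $\rho_{n+1}=\rho_n+2r_n$, so that $\rho_n<2$. Set
$$\sigma_n=\sup_{z\in Q_{\rho_n}}\chi\Big(\sup_{Q_{r_n}(z)}w\Big)\le T.$$
Lemma 5(a) gives
$$\sup_{Q_{r_n}(z)}w\preceq r_n^2\Big(\sup_{Q_{2r_n}(z)}w\Big)^2+C\operatorname{avg}_{Q_{2r_n}(z)}w.$$
Cover $Q_{2r_n}(z)$ by at most $C$ cylinders of radius $r_{n+1}$ centred in it, and bound its supremum by the sum of theirs. Applying $\chi$ and (7), we get
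$$\sigma_n\le C_1r_n^2\sigma_{n+1}^2+C_1,$$
where $C_1=C_1(d)\ge1$ does not depend on $r_0$.

Fix $r_0=1/(10C_1)$. Since $\sigma_{n+1}\le T$, we have $\sigma_n\le2C_1$ for large $n$. Downward induction then gives $\sigma_0\le2C_1$. Covering $Q_1$ by cylinders of radius $r_0$, we conclude that $K=\chi(U_1)\le K_0(d)$. ∎

**Proposition 9.** For every $T\ge1$ and $k\ge1$,
$$U_1^k\preceq C_T(2K)^k\,U_3S,\qquad\text{where }S=\sum_{i\ge0}T^{-i}U_3^i.$$

*Proof.* Note that $U_3S\preceq TS$. In case (P), Lemma 8 with $b=S$ gives
$$U_1^k\preceq U_3U_1^{k-1}S\preceq C_TK^{k-1}U_3S.$$

In case (E), apply $\mathcal N$ to (3) and (4) with $\rho=1$, $\rho'=3$ and $\delta=1$:
$$\mathcal NU_{\rho_g}\preceq2\cdot4^{-g}U_3\,\mathcal NU_{\rho_{g+1}}+C2^{g(d+2)}\Phi.$$
Iterate this inequality. The remainder eventually vanishes by nilpotency, so
$$\mathcal NU_1\preceq C\sum_{g\ge0}2^{g(d+4)-g^2}U_3^g\Phi\preceq C_TS\Phi.$$
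Now use Lemma 8 with $b=S\Phi$, together with $\Phi\preceq\mathcal NU_3$:
$$\mathcal N(U_1^k)=kU_1^{k-1}\mathcal NU_1\preceq C_TkK^{k-1}S\Phi\preceq C_T(2K)^k\mathcal N(U_3S).$$
Neither $U_1^k$ nor $U_3S$ has a constant term, so we may remove $\mathcal N$. ∎

**Proof of Theorem 4.** Fix $N$. Let $M\ge1$ be the least number such that
$$U_1^k\preceq M(2K)^kW$$
for all $k\ge1$, all $m$ and all solutions. It is finite by the last assertion of Lemma 6.

Cover $Q_4$ by $J=J(d)$ cylinders $Q_{1/2}(z_i)$ with $z_i=(x_i,t_i)\in Q_4$. Let $Y_i$ be the supremum of $w$ over the $i$-th cylinder. The rescaling of $w$ by $1/2$ around $z_i$ is again a solution. The definition of $M$ and Lemma 5(b) therefore give
$$Y_i^k\preceq M(8K)^k\inf_{|x-x_i|<1/2}w(x,t_i+16)\preceq CM(8K)^kA.$$

We have $U_4^k\preceq(Y_1+\dots+Y_J)^k$. Each of the $J^k$ terms in the expansion is $\preceq(CM)^l(8K)^kA^l$ for some $1\le l\le J$. By Lemma 5(c),
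$$U_4^k\preceq M^JC^kW\qquad\text{for all }k\ge1.$$

Choose $n=n(d)$ with $J(1-\theta)^n\le1/2$. Apply Lemma 6 a total of $n$ times, reducing the radius by $1/n$ each time. For some $T=T(d)$, this gives
$$U_3^k\preceq M^{1/2}T^kW\qquad\text{for all }k\ge1.$$
Proposition 9, with $2T$ in place of $T$, now gives $U_1^k\preceq CM^{1/2}(2K)^kW$. Hence $M\le CM^{1/2}$, and $M$ is bounded independently of $N$. ∎

## 6. Application to the branching processes

We use three families $(\mathcal R_z)_{z\in\Omega}$ of finite measures on the space of nonzero finite measures.

1. For SBM at fixed times, $\Omega=\mathbb R^d\times(0,\infty)$, and $\mathcal R_{x,t}$ is the canonical (Lévy) measure of $X_t$ under $P_{\delta_x}$.
2. For BBM, $\Omega$ is the same, and $\mathcal R_{x,t}=P_{\delta_x}(X_t\in\cdot\,,\ X_t\ne0)$.
3. For a bounded smooth domain $D$, $\Omega=D\times\mathbb R$, and $\mathcal R_{x,t}$ is the canonical measure of $X_D$ under $P_{\delta_x}$. It does not depend on $t$.

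The following facts are standard; see [D2, D4, LG]. The total mass $u(z)$ of $\mathcal R_z$ is at most $1/t$ in families 1 and 2. It is at most $C\operatorname{dist}(x,\partial D)^{-2}$ in family 3. For bounded continuous $f\ge0$, the function
$$V_f(z)=\int(1-e^{-\langle\nu,f\rangle})\,\mathcal R_z(d\nu)$$
is smooth and solves $LV_f=-V_f^2$.

Let $*$ denote convolution with respect to addition of measures, with unit $\mathbf e$. Put $\mathcal R_{\mu,t}=\int\mathcal R_{x,t}\,\mu(dx)$. In families 1 and 3, the law of $X_t$ or $X_D$ under $P_\mu$ is
$$e^{-\langle\mu,u(\cdot,t)\rangle}\Big(\mathbf e+\sum_{k\ge1}\frac{\mathcal R_{\mu,t}^{*k}}{k!}\Big). \tag{8}$$
For BBM started from $\sum_i\delta_{x_i}$, the law of $X_t$ is the convolution of the measures $(1-u)\mathbf e+\mathcal R_{x_i,t}$. For both processes, $X_t$ almost surely has compact support when $t>0$.

In this section, assume $d\le5$ in families 1 and 2, and $d\le15$ in family 3.

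**Proposition 10.** Let $z_0=(x_0,t_0)$. Suppose that $\overline{Q_{10r}(z_0)}\subset\Omega$, and that $2r^2u\le1$ on a neighbourhood of this set. Then for $z_1,\dots,z_k\in Q_r(z_0)$ and $|y-x_0|<r$,
$$\mathcal R_{z_1}*\dots*\mathcal R_{z_k}\le C^kr^{2-2k}\,\mathcal R_{y,\,t_0+64r^2}.$$

*Proof.* We use Poisson sampling, as in [SS2]. Take $\beta>0$ and bounded continuous functions $f_1=1,f_2,\dots,f_m\ge0$. For a multi-index $\alpha$, put
$$w_\alpha(z)=\int\prod_{i=1}^m\frac{(\beta\langle\nu,f_i\rangle)^{\alpha_i}}{\alpha_i!}e^{-\beta\langle\nu,f_i\rangle}\,\mathcal R_z(d\nu).$$
For $\xi\in[0,1]^m$, write $V^\xi=V_f$ with $f=\beta\sum_i(1-\xi_i)f_i$. Then
$$w:=\sum_{\alpha\ne0}w_\alpha\xi^\alpha=V^0-V^\xi,\qquad Lw=w^2-2V^0w,\qquad0\le V^0\le u.$$

The series is bounded by $u$ on the complex unit polydisc, so its coefficients are continuous in $z$ by Vitali's theorem. They satisfy the coefficientwise equation in distributions, and are smooth by induction on the degree.

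After rescaling by $r$ around $z_0$, each truncation of $w$ satisfies (1). Theorem 4 gives
$$w(z_1)\cdots w(z_k)\preceq C^kr^{2-2k}w(y,t_0+64r^2).$$

Identify $w(z)$ with the measure $\sum_{\alpha\ne0}w_\alpha(z)\delta_{\alpha/\beta}$ on $\mathbb R^m$, so that products become convolutions. Let $\beta\to\infty$. By the law of large numbers, this measure converges weakly to the image of $\mathcal R_z$ under $\nu\mapsto(\langle\nu,f_i\rangle)_{i\le m}$. The omitted term $w_0$ tends to zero because $f_1=1$.

The claimed inequality therefore holds on all cylinder sets. The monotone class theorem extends it to all Borel sets. ∎

**Proof of the classifications in Theorems 1 and 2.** Let $H$ be harmonic, or $X$-harmonic in $\mathbb R^d$. Let $R\ge1$ and $t=R^2$. In family 3 take $D=B_R$. In every family, $u(x,t)\le CR^{-2}$ for $|x|\le R/2$.

For a small $c=c(d)$, Proposition 10 applies with $z_0=(0,t)$ and $r=cR$. Put $t'=t+64r^2$. The mean value property and (8), or its BBM counterpart, give $\int H\,d\mathcal R_{0,t'}\le CH(\delta_0)$. Therefore
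$$\int H\,d(\mathcal R_{x_1,t}*\dots*\mathcal R_{x_k,t})\le C^kR^{2-2k}H(\delta_0)\qquad\text{for }|x_i|<cR. \tag{9}$$

Put $a=H(0)$ and $h_R(x)=\int H\,d\mathcal R_{x,t}$. By (9) with $k=1$, we have $0\le h_R\le CH(\delta_0)$ on $B_{cR}$.

Fix a compactly supported $\mu$. Integrate $H$ against (8), or against its BBM counterpart, and use (9) for the terms with $k\ge2$. This gives
$$H(\mu)=a+\langle\mu,h_R\rangle+O(R^{-2})\qquad\text{as }R\to\infty.$$
Taking $\mu=\delta_x$ shows that $h_R$ converges pointwise to $h(x)=H(\delta_x)-a$, and that $0\le h\le CH(\delta_0)$. By dominated convergence,
$$H(\mu)=a+\langle\mu,h\rangle.$$

Now use the first moment formula. In Theorem 1 it gives $h=e^{s\Delta}h$ for all $s>0$. In Theorem 2 it gives the mean value property of $h$ on all spheres. Since $h$ is bounded, it is a constant $b\ge0$ in either case.

For $\mu$ without compact support in Theorem 1, we get $H(\mu)=E_\mu H(X_1)=a+b|\mu|$. Conversely, the first moment formula shows that $a+b|\mu|$ is harmonic in both senses. ∎

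**Proof of the inequalities in Theorem 3.** In this proof, constants may depend on all the data. In (b), set $s=1$ and $t=2$. Let $F$ be the union of the two supports.

For fixed $0<s'<t'$, repeated use of Proposition 10 with $k=1$ gives
$$\mathcal R_{x,s'}\le C\mathcal R_{y,t'}\qquad\text{for all }x,y\in F.$$
To see this in (a), use $n$ equal steps from $x$ to $y$ with $r^2=(t'-s')/(64n)$. For large $n$ the steps are shorter than $r$, and the proposition applies. In (b), time plays no role, and we use a chain of small balls in $D$.

Fix $y\in F$, $s'\in(s,t)$ and a small $r>0$. Then, for all $k\ge1$,
$$\mathcal R_{\mu,s}^{*k}\le C_1^k\mathcal R_{y,s'}^{*k}\le C_2^k\mathcal R_{y,s'+64r^2}\le C_3^k\mathcal R_{\mu',t}.$$
By (8), the law under $P_\mu$ is at most $\mathbf e+e^{C_3}\mathcal R_{\mu',t}$. The law under $P_{\mu'}$ is at least $c(\mathbf e+\mathcal R_{\mu',t})$. ∎

## 7. Sharpness

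Let $v>0$ be a bounded smooth solution of $-\Delta v=v^2$ on $\mathbb R^d$. In families 1 and 2, let $\mathcal P$ and $\mathcal G$ be the heat semigroup and its Duhamel operator. In family 3, let them be the Poisson and Green operators of $D$. In each case $v=\mathcal Pv+\mathcal G(v^2)$.

For SBM, put $a_n(z)=\frac1{n!}\int\langle\nu,v\rangle^n\,\mathcal R_z(d\nu)$. For BBM, replace $\langle\nu,v\rangle^n/n!$ by the $n$-th elementary symmetric function of the values of $v$ at the particles. The standard moment recursion, obtained by differentiating the log-Laplace equation or the generating function equation, is
$$a_1=\mathcal Pv,\qquad a_n=\sum_{i=1}^{n-1}\mathcal G(a_ia_{n-i}).$$
By induction, the partial sums of $\underline v=\sum_na_n$ are at most $v$. Hence $\underline v\le v$ and $\underline v=\mathcal Pv+\mathcal G(\underline v^2)$. The difference $\zeta=v-\underline v\ge0$ satisfies
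$$\zeta=\mathcal G\big((v+\underline v)\zeta\big). \tag{10}$$

If $\zeta=0$, then (8) shows that
$$H_v(\mu)=e^{\langle\mu,v\rangle}$$
has the mean value property for the family in question. For BBM, the same holds for $H_v(\sum_i\delta_{x_i})=\prod_i(1+v(x_i))$. Neither function is affine in $|\mu|$.

### Harmonic functions for $d\ge6$

The function
$$v(x)=\frac{24}{(1+x_1^2+\dots+x_6^2)^2}$$
solves $-\Delta v=v^2$. Gronwall's inequality in (10) gives $\zeta=0$, so $H_v$ is harmonic. This completes the proof of Theorem 1.

### $X$-harmonic functions for $d\ge16$

Put $\Lambda=2(d-4)$. Let $v$ be the regular radial solution with $v(0)=1$. It is global and satisfies
$$0<v(x)<\Lambda|x|^{-2}. \tag{11}$$
This goes back to Joseph and Lundgren [JL]; we include a proof.

With $\tau=\log r$ and $y=r^2v$, the equation becomes
$$y''+2\kappa y'-\Lambda y+y^2=0,\qquad\kappa=(d-6)/2.$$
For $d\ge16$ we have $\kappa^2>\Lambda$. The function $g=e^{\kappa\tau}(\Lambda-y)$ is positive and increasing near $-\infty$, and it satisfies $g''=(\kappa^2-y)g$. It is therefore convex as long as it is positive, so it never vanishes. Thus $y<\Lambda$. The energy $\frac12y'^2-\frac12\Lambda y^2+\frac13y^3$ decreases strictly from the value $0$ at $-\infty$, so $y$ never vanishes either. This proves (11) and global existence.

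Let $D$ be a ball centred at the origin. By (10) and (11), $\zeta\in H_0^1(D)$ and
$$\int_D|\nabla\zeta|^2\le4(d-4)\int_D\frac{\zeta^2}{|x|^2}.$$
For $d\ge16$ we have $4(d-4)<(d-2)^2/4$. Hardy's inequality then forces $\zeta=0$.

For any open $D'$ with $\operatorname{supp}\mu\subset D'\Subset D$, the Markov property of exit measures gives
$$E_\mu H_v(X_{D'})=E_\mu E_{X_{D'}}H_v(X_D)=E_\mu H_v(X_D)=H_v(\mu).$$
So $H_v$ is $X$-harmonic in $\mathbb R^d$. This completes the proof of Theorem 2.

### Failure of the Harnack inequalities

Both constructions apply equally to $v_n(x)=n^2v(nx)$. We have $H_{v_n}(\delta_0)\to\infty$, while $H_{v_n}(\delta_{e_1})$ stays bounded. Take $\mu=\delta_0$ and $\mu'=\delta_{e_1}$. Then Theorem 3(a) fails for $d\ge6$, and Theorem 3(b) fails for $d\ge16$ with $D=B_2$. This completes the proof of Theorem 3. ∎

### The finiteness conjecture

Salisbury and Sezer [SS1] conjectured that a $[0,\infty]$-valued $X$-harmonic function that is finite at one (nonzero) measure is finite everywhere. For $d\le15$, this follows from Theorem 3(b), applied in a smooth relatively compact subdomain containing both supports. For $d\ge16$, the function $\sum_n2^{-n}H_{v_n}$ is a counterexample. It is infinite at $\delta_0$, and by (11) it is finite at $\delta_x$ for every $x\ne0$.

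## References

[CR] M. G. Crandall and P. H. Rabinowitz, Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems, *Arch. Rational Mech. Anal.* 58 (1975).

[D1] E. B. Dynkin, Exit laws and excessive functions for superprocesses, *Teor. Veroyatnost. i Primenen.* 44 (1999).

[D2] E. B. Dynkin, *Diffusions, Superdiffusions and Partial Differential Equations*, AMS, 2002.

[D3] E. B. Dynkin, Harmonic functions and exit boundary of superdiffusion, *J. Funct. Anal.* 206 (2004).

[D4] E. B. Dynkin, *Superdiffusions and Positive Solutions of Nonlinear Partial Differential Equations*, AMS, 2004.

[D5] E. B. Dynkin, On extreme X-harmonic functions, *Math. Res. Lett.* 13 (2006).

[EP1] S. N. Evans and E. Perkins, Measure-valued Markov branching processes conditioned on non-extinction, *Israel J. Math.* 71 (1990).

[EP2] S. N. Evans and E. Perkins, Absolute continuity results for superprocesses with some applications, *Trans. Amer. Math. Soc.* 325 (1991).

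[HL] Q. Han and F. Lin, *Elliptic Partial Differential Equations*, 2nd ed., AMS, 2011.

[JL] D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, *Arch. Rational Mech. Anal.* 49 (1973).

[LG] J.-F. Le Gall, *Spatial Branching Processes, Random Snakes and Partial Differential Equations*, Birkhäuser, 1999.

[O1] L. Overbeck, Conditioned super-Brownian motion, *Probab. Theory Related Fields* 96 (1993).

[O2] L. Overbeck, Martin boundaries of some branching processes, *Ann. Inst. H. Poincaré Probab. Statist.* 30 (1994).

[PQS] P. Poláčik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, II, *Indiana Univ. Math. J.* 56 (2007).

[Q] P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, *Duke Math. J.* 170 (2021).

[SS1] T. S. Salisbury and A. D. Sezer, Moment densities of super-Brownian motion, and a Harnack estimate for a class of X-harmonic functions, arXiv:1206.6789.

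[SS2] T. S. Salisbury and A. D. Sezer, Conditioning super-Brownian motion on its boundary statistics, and fragmentation, *Ann. Probab.* 41 (2013).

[SV] T. S. Salisbury and J. Verzani, On the conditioned exit measures of super Brownian motion, *Probab. Theory Related Fields* 115 (1999).

[Se] A. D. Sezer, Exit densities of super-Brownian motion as extreme X-harmonic functions, arXiv:1305.1351.

[V] J. Verzani, A class of extreme X-harmonic functions, *Commun. Stoch. Anal.* 2 (2008).
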